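\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,mathtools}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lthm}{Theorem}
\renewcommand{\thelthm}{\Alph{lthm}}
\numberwithin{equation}{section}

\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\Qp}{\QQ_p}
\newcommand{\Zp}{\ZZ_p}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\tA}{\widetilde{\mathbf{A}}}
\newcommand{\tB}{\widetilde{\mathbf{B}}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\X}{\mathcal{X}}
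\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\vp}{\varphi}
\newcommand{\Iw}{\mathrm{Iw}}
\newcommand{\DdR}{\mathbb{D}_{\mathrm{dR}}}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\ev}{ev}
\DeclareFontFamily{U}{wncy}{}
\DeclareFontShape{U}{wncy}{m}{n}{<->wncyr10}{}
\DeclareSymbolFont{mcy}{U}{wncy}{m}{n}
\DeclareMathSymbol{\sha}{\mathord}{mcy}{"58}

\begin{document}

\title[Selmer ranks over cyclotomic extensions]{On the ranks of Bloch--Kato Selmer groups of regular Galois representations over cyclotomic extensions}
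\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $V$ be a geometric $p$-adic representation of $G_\QQ$ with distinct Hodge--Tate weights, none of whose constituents at $p$ is induced. We give an exact formula, in terms of ranks of Iwasawa modules, for the dimension of the Bloch--Kato Selmer group of all but finitely many cyclotomic twists of $V$. We also show that the Shafarevich--Tate groups over $\QQ(\mu_{p^n})$ have length $O(p^n)$. There is no restriction on the dimension, the slopes or the size of the Galois image. For every symmetric power of Ramanujan's cusp form and $p=3,5,7$, we deduce the rank part of the Bloch--Kato conjecture for almost all non-central twists, and the vanishing of the Selmer group for almost all central ones.
\end{abstract}

\maketitle

\section{Introduction}

Fix an odd prime $p$ and a finite extension $E/\Qp$, with ring of integers $\cO$ and uniformiser $\varpi$. Let $V$ be a $d$-dimensional $E$-linear representation of $G_\QQ$ which is de Rham at $p$ and unramified outside a finite set $S\ni p$, and let $T\subset V$ be a stable lattice. Put $K_n=\QQ(\mu_{p^n})$, $\Gamma=\Gal(K_\infty/\QQ)$ and $\Lambda=\cO\lb\Gamma\rb$, and let $\Delta$ be the torsion subgroup of $\Gamma$. The cyclotomic character $\chi$ has Hodge--Tate weight $+1$. A character of $\Gamma$ is \emph{algebraic} if it is the product of a power of $\chi$ and a character of finite order. This article concerns the Bloch--Kato Selmer groups \cite{BK} of the twists $W=V(\kappa^{-1})$, with $\kappa$ algebraic.

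Write $d^-(W)$ for the multiplicity of $-1$ as an eigenvalue of complex conjugation, and $h(W)=\dim\Fil^0\DdR(W)$ for the number of Hodge--Tate weights $\le0$. When $V$ comes from a cuspidal automorphic representation, one expects that
\begin{equation}\label{eq:expected}
\dim H^1_f(\QQ,W)=\max\{0,\ d^-(W)-h(W)\}
\end{equation}
for all but finitely many $\kappa$. Away from the centre of the functional equation this is the rank part of the Bloch--Kato conjecture. At the centre it is the analogue of Mazur's conjecture that Mordell--Weil ranks are bounded in the cyclotomic tower.

\subsection*{The ordinary case}

Let $\HH^1(T)$ be the global Iwasawa cohomology of $T$. For a character $\eta$ of $\Delta$ and a $G_{\Qp}$-stable subspace $V'\subset V$, put
\[
r^\eta(V')=\rank_{\Lambda^\eta}\ker\big(\HH^1(T)^\eta\to H^1_{\Iw}(\Qp,V/V')\big).
\]
This is the rank of a Selmer group in the sense of Greenberg \cite{Gre}. Suppose that some such subspace $V^+$ accounts for exactly the positive Hodge--Tate weights. The control theorems of Mazur \cite{Maz} and Ochiai \cite{Och} rest on the fact that the local conditions at $p$ are then interpolated by $H^1_{\Iw}(\Qp,V^+)$. In particular, $H^1_f(\QQ,W)$ has dimension $r^\eta(V^+)$ for almost all $\kappa$ of finite order extending $\eta$.

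\subsection*{The non-ordinary case}

If there is no $V^+$, no such interpolation exists. Indeed, the universal norms come, up to torsion, from the largest subrepresentation with positive weights. This was conjectured by Nekov\'a\v r and proved by Perrin-Riou \cite{PR00} for crystalline representations and by Berger \cite{Ber05} in general.

For a modular form $d^-(W)=1$, so there is only one global class to follow, and the Selmer ranks are bounded by the work of Kato \cite{Kato}. The growth of the Shafarevich--Tate groups of supersingular elliptic curves was found by Kurihara \cite{Kur}, Kobayashi \cite{Kob}, Perrin-Riou \cite{PR03} and Sprung \cite{Spr}. Lei, Loeffler and Zerbes \cite{LLZ}, whose article is our starting point, obtained an explicit upper bound of order $p^n$ for forms of weight $3\le k\le p$ with $\ord_p(a_p)>\frac{k-1}{2p}$.

In higher dimension a determinant of global classes has to be non-zero at almost every character, and Berger's theorem does not decide this. Lei and Ponsinet \cite{LP} give sufficient conditions for supersingular abelian varieties, in terms of Coleman maps. For symmetric powers of non-CM forms there are Euler system results for small exponents, such as \cite{BLV}, and the theorem of Newton and Thorne \cite{NT23} on even powers in motivic weight $0$. We know of no earlier work proving \eqref{eq:expected} for all the symmetric powers of a non-CM form.

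\subsection*{Higher dimensions}

Call a representation of $G_{\Qp}$ \emph{strongly irreducible} if it is absolutely irreducible on every open subgroup. We say that $V$ satisfies (H) if one of the following holds.
\begin{itemize}
\item[(H1)] The Hodge--Tate weights of $V$ are distinct, and every Jordan--H\"older factor of $V|_{G_{\Qp}}$ is strongly irreducible.
\item[(H2)] $V|_{G_{\Qp}}$ is strongly irreducible, and one of its Hodge--Tate weights has multiplicity one.
\end{itemize}
After enlarging $E$, condition (H1) holds whenever $V$ is crystalline with distinct weights and no ratio of Frobenius eigenvalues is a root of unity other than $1$. It also holds for every symmetric power of a newform of weight $\ge2$ and level prime to $p$ with $a_p\ne0$ (see the appendix).

\begin{lthm}\label{thm:A}
Suppose that $V$ satisfies \textup{(H)}. For all but finitely many algebraic characters $\kappa$ we have
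\[
\dim H^1_f\big(\QQ,V(\kappa^{-1})\big)=\max_{V'}\Big\{r^\eta(V')-h\big(V'(\kappa^{-1})\big)\Big\},
\]
where $\eta=\kappa|_\Delta$ and $V'$ runs over the $G_{\Qp}$-stable subspaces of $V$.
\end{lthm}

So \eqref{eq:expected} holds if Greenberg's Selmer groups have the least possible ranks. Under (H2) it follows from the weak Leopoldt conjecture alone (Corollary~\ref{cor:ranks}). The same method bounds the Shafarevich--Tate group $\sha(K_n,T)$, the quotient of $H^1_f(K_n,V/T)$ by its divisible part, with no global hypothesis.

\begin{lthm}\label{thm:B}
If $V$ satisfies \textup{(H)}, then $\len_\cO\sha(K_n,T)=O(p^n)$.
\end{lthm}

For residually reducible modular forms, the weak Leopoldt conjecture is supplied by the Ferrero--Washington theorem. This gives the following.

\begin{lthm}\label{thm:C}
Let $f$ be a newform of weight $\ge2$ whose $p$-adic representation $V_f$ is residually reducible and is strongly irreducible at $p$. Let $b\ge1$. Then \eqref{eq:expected} holds for $W=(\Sym^bV_f)(\kappa^{-1})$ and all but finitely many algebraic $\kappa$. For these $\kappa$,
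\[
\dim H^1_f(\QQ,W)=
\begin{cases}
0&\text{if $W$ has motivic weight $-1$,}\\
\ord_{s=0}L(W^*(1),s)&\text{otherwise.}
\end{cases}
\]
\end{lthm}

Examples are Ramanujan's form of weight $12$ with $p=3,5,7$, and an infinite family of elliptic curves with $p=5$. We do not prove that the central $L$-values are non-zero, and we do not compute the ranks $r^\eta(V')$ in general. The case $a_p=0$ is excluded by (H).

\subsection*{Method of proof}

The main step is local. Theorem~\ref{thm:local} says that \emph{every} $\Lambda$-submodule of $H^1_{\Iw}(\Qp,T)$ is as transverse to almost all the Bloch--Kato subspaces as the subrepresentations allow. Under (H2) these subspaces are even Zariski dense in the Grassmannian (Theorem~\ref{thm:dense}).

In \S\ref{S:limit} we let the conductor of $\kappa$ tend to infinity. In the limit, Iwasawa cohomology becomes a copy of $V$, and the Bloch--Kato subspace becomes the sum of the Hodge--Tate eigenspaces of positive weight. This does not suffice when the Galois image is small: for a symmetric cube, the Galois orbit of the limiting plane lies on a curve in a four-dimensional Grassmannian. In \S\ref{S:indep} we therefore compute the whole asymptotic expansion, whose coefficients are polynomials in the Sen operator. It shows that the linear relations satisfied in the limit are stable under a much larger Lie algebra than that of the Galois image.

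Several ingredients are due to others. The formula for the dual exponential is that of Cherbonnier and Colmez \cite{CC99}. The perturbation argument of \S\ref{ss:twisted} is Colmez's \cite[Chapter~V]{Col10b}, and our limit map is modelled on his direct image under a local diffeomorphism \cite{Col10a}, here the logarithm. Highly ramified twists of de Rham representations were studied by Rodrigues Jacinto \cite{RJ}. The recognition of $\mathfrak{gl}_d$ in \S\ref{ss:lie} follows arguments of Kostant and Gabber \cite[Chapter~1]{Katz}.

\section{Background from $p$-adic Hodge theory}

Unadorned tensor products are over $\Zp$. In \S\S\ref{ss:rings}--\ref{ss:position}, $V$ may be any $E$-linear de Rham representation of $G_{\Qp}$.

\subsection{Iwasawa algebras and Iwasawa cohomology}\label{ss:iw}

For $n\ge1$, let $\gamma_n$ be the generator of $\Gamma_n=\Gal(K_\infty/K_n)$ with $\chi(\gamma_n)=\exp(p^n)$. Thus $\gamma_{n+1}=\gamma_n^p$, and $\Lambda^\eta=\cO\lb\gamma_1-1\rb$ for each $\eta$. Put $F_n=\Qp(\mu_{p^n})$ and
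\[
H^i_{\Iw}(\QQ_\ell,T)=\varprojlim_n\bigoplus_{v\mid\ell}H^i(K_{n,v},T),\qquad
\HH^i(T)=\varprojlim_nH^i(G_{K_n,S},T).
\]
We use the following standard facts \cite{PR95}. These $\Lambda$-modules are finitely generated, and vanish for $i>2$. The module $H^1_{\Iw}(\Qp,T)^\eta$ has rank $d$, and all the other local modules are torsion. Globally,
\begin{equation}\label{eq:euler}
\rank\HH^1(T)^\eta=d^-(V(\eta^{-1}))+\delta^\eta(V),\qquad\delta^\eta(V)\coloneqq\rank\HH^2(T)^\eta.
\end{equation}
The weak Leopoldt conjecture states that $\delta^\eta(V)=0$. There are exact sequences
\begin{equation}\label{eq:descent}
0\to\HH^i(T)_{\Gamma_n}\to H^i(G_{K_n,S},T)\to\HH^{i+1}(T)^{\Gamma_n}\to0,
\end{equation}
and likewise for the local modules. For all but finitely many $\kappa$, the local and global cohomology of $V(\kappa^{-1})$ is obtained by specialising these modules at $\kappa$.

\subsection{Period rings}\label{ss:rings}

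Our reference is \cite{Col08}. Let $C=\mathbb{C}_p$, and let $v^\flat$ be the valuation on its tilt induced by $\ord_p$. Put $\tA=W(C^\flat)$, $\tB=\tA[1/p]$ and $L=W(\overline{\mathbb{F}}_p)[1/p]$. We view $L$ inside both $\tB$ and $C$. For $x=\sum p^i[x_i]\in\tB$ and $s>0$, put
\[
w_k(x)=\min_{i\le k}v^\flat(x_i),\qquad v_s(x)=\inf_k\big(k+s\,w_k(x)\big).
\]
The $w_k$ are ultrametric. They define the weak topology on $\tA$, which is complete. The elements with $k+s\,w_k(x)\to\infty$ as $k\to\infty$ form subrings $\tA^s\subset\tA$ and $\tB^s\subset\tB$, on which $v_s$ is a multiplicative valuation. We have
\begin{equation}\label{eq:val}
w_k(\vp x)=p\,w_k(x),\qquad v_s(\vp x)=v_{ps}(x),\qquad v_s(x)\ge v_{ps}(x)/p\quad\text{if }x\in\tA.
\end{equation}
We extend $w_k$ and $v_s$ to $\tB\otimes T$ by taking the minimum over the coordinates in a $\Zp$-basis of $T$.

Fix compatible roots of unity $\zeta_{p^n}$, and let $\pi\in\tA$ and $t=\log(1+\pi)$ be the associated elements. The map $\vp^{-n}$ gives an embedding $\iota_n$ of $\tB^{p^{-n}}$ in $\mathbf{B}^+_{\mathrm{dR}}$, with $\iota_n(1+\pi)=\zeta_{p^n}\exp(t/p^n)$. Its composite with Fontaine's map to $C$ is denoted by $\theta_n$. It satisfies $\ord_p\theta_n(x)\ge v_{p^{-n}}(x)$.

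Let $\bA\subset\tA\otimes\cO$ be the $p$-adic completion of $\cO\lb\pi\rb[1/\pi]$. For $s<1$, the ring $\bA^s=\bA\cap(\tA^s\otimes\cO)$ consists of the series converging for $0<\ord_p\pi\le sp/(p-1)$. It is complete for the Gauss norm on the inner circle, which is equivalent to the norm defined by $v_s$. Laurent polynomials are dense in it.

\subsection{Overconvergence and the dual exponential map}

Let $D\subset\tA\otimes T$ be the $(\vp,\Gamma)$-module of $T$. It is free of rank $d$ over $\bA$, and is fixed by $G_{F_\infty}$.

\begin{theorem}[Fontaine, Cherbonnier--Colmez, Berger]\label{thm:CC}
There is a basis $e_1,\dots,e_d$ of $D$ such that the following hold for every large integer $a$, with $r=p^{-a}$ and $D^s=\bigoplus\bA^se_i$.
\begin{itemize}
\item[(a)] For $s\le pr$, the $e_i$ form a basis of $\tA^s\otimes T$ over $\tA^s\otimes\cO$, and $\Gamma$ acts continuously on $D^s$. For $s\le r$, the $\vp(e_i)$ form a basis of $D^s$, and $D^s=\bigoplus_{i=0}^{p-1}(1+\pi)^i\vp(D^{ps})$.
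\item[(b)] There is a functorial $\Lambda$-isomorphism $H^1_{\Iw}(\Qp,T)\cong D^{\psi=1}$, and $D^{\psi=1}\subset D^s$ for some $s>0$.
\item[(c)] For $n\ge a$, $\iota_n$ maps $D^{p^{-n}}$ into $\Fil^0\big(F_n(\!(t)\!)\otimes\DdR(V)\big)$. For $n\gg0$ and $x\in D^{\psi=1}$, the coefficient of $t^0$ in $p^{-n}\iota_n(x)$ is the dual exponential of the image of $x$ in $H^1(F_n,V)$.
\end{itemize}
\end{theorem}

See \cite{CC98}, \cite[\S\S II.1, III.3 and Theorem~IV.2.1]{CC99} and \cite[\S5]{Ber02}. We fix such an $a$.

Let $k_1,\dots,k_d$ be the Hodge--Tate weights. Choose a basis $\fv_1,\dots,\fv_d$ of $\DdR(V)$ adapted to the filtration, with $\fv_i\in\Fil^{-k_i}$. The images $u_i$ of the $t^{k_i}\fv_i$ form a basis of $C\otimes V$ over $C\otimes E$, with dual basis $u_i^*$. The Sen operator $\Theta$ is given by $\Theta u_i=k_iu_i$. We put $I=\{i:k_i\le0\}$, so that $\#I=h(V)$.

\section{A limit of dual exponential maps}\label{S:limit}

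Fix $\eta$, and put $M=H^1_{\Iw}(\Qp,T)^\eta$. Sequences indexed by $m$ need only be defined for $m\gg0$. We write $O(p^{lm})$ for a sequence of elements or operators whose norms are at most a constant times $p^{-lm}$. The norm is the one attached to $v_r$, unless another is specified.

\subsection{Twisted module structures}\label{ss:twisted}

Let $s\in\{r,pr\}$, and let $\widehat D^s$ be the completion of $D^s[1/p]$ for the Gauss norm in the basis $(e_i)$. Since $\gamma_me_i\to e_i$ and $\gamma_m(\pi)/\pi\to1$, we have $\gamma_m\to1$ in the operator norm on $\widehat D^s$. Hence $\gamma_m=\exp(p^m\nabla)$ for $m\gg0$, where $\nabla=\lim p^{-m}(\gamma_m-1)$ is bounded. Put
\[
\Pi_m=(1+\pi)^{(\chi(\gamma_m)-1)/p^m}\gamma_m-1.
\]
For $\xi\in D$ we have
\begin{equation}\label{eq:Pi}
\begin{gathered}
(\gamma_m-1)\big((1+\pi)\vp^m(\xi)\big)=(1+\pi)\vp^m(\Pi_m\xi),\\
\vp\circ(1+\Pi_{m+1})=(1+\Pi_m)^p\circ\vp.
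\end{gathered}
\end{equation}
On $\widehat D^s$ we have $\Pi_m=\pi+O(p^m)$. So for $m\gg0$ the operator $\Pi_m$ is bijective on $D^s$ and multiplies norms by $|\pi|$. Thus $F(\Pi_m)$ is defined for every $F\in\bA^s$, and it preserves $D^s$.

\begin{lemma}\label{lem:telescope}
Let $B$ be a bounded operator on $\widehat D^s$. For $m\gg0$ and $F\in\bA^s$,
\[
\|B\,F(\Pi_m)-F\,B\|\le\|B\,\Pi_m-\pi B\|\cdot|F|/|\pi|.
\]
\end{lemma}

\begin{proof}
It is enough to treat $F=\pi^{\pm i}$ with $i\ge1$. Use the identities
\begin{align*}
B\Pi_m^i-\pi^iB&=\textstyle\sum_{l=0}^{i-1}\pi^l(B\Pi_m-\pi B)\Pi_m^{i-1-l},\\
B\Pi_m^{-i}-\pi^{-i}B&=-\pi^{-i}(B\Pi_m^i-\pi^iB)\Pi_m^{-i}.\qedhere
\end{align*}
\end{proof}

Taking $B=1$, we see that $\sum F_ie_i\mapsto\sum F_i(\Pi_m)e_i$ is of the form $1+O(p^m)$. For $m\gg0$ it is therefore an isometric bijection of $D^s$.

\begin{definition}
Let $J_m$ be the inverse of this bijection. Let $R_m$ be the $\bA^r$-linear automorphism of $D^r$ such that $R_mJ_m\vp(e_i)=\vp(e_i)$ for all $i$.
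\end{definition}

The maps $J_m$ for $s=r$ and $s=pr$ agree on $D^{pr}$. We have $J_mF(\Pi_m)=FJ_m$ and $J_m=1+O(p^m)$. In particular $R_m$ exists for $m\gg0$, and $R_m=1+O(p^m)$. Moreover
\begin{equation}\label{eq:JR}
\vp\circ J_{m+1}=R_m\circ J_m\circ\vp\quad\text{on }D^{pr},
\end{equation}
because by \eqref{eq:Pi} both sides send $F(\Pi_{m+1})e_i$ to $\vp(F)\vp(e_i)$.

Let $j:\Lambda\to\cO\lb\pi\rb$ be the continuous $\cO$-algebra map with $j|_\Delta=\eta$ and $j(\gamma_1)=(1+\pi)^p$. Put $j_m=\vp^{-m}\circ j$, so that $j_m(\gamma_m)=1+\pi$. Consider the $\Lambda$-module
\[
\cD^s_m=\bigoplus_{i\in(\ZZ/p^m)^\times}(1+\pi)^i\vp^m(D^s)
=\Lambda\otimes_{\cO\lb\Gamma_m\rb}(1+\pi)\vp^m(D^s).
\]
By \eqref{eq:Pi} there is a unique $j_m$-semilinear map
\[
z_m:\cD^s_m\to\tA^s\otimes T\quad\text{with}\quad z_m\big((1+\pi)\vp^m(\xi)\big)=J_m\xi.
\]
Theorem~\ref{thm:CC} shows that $\cD^{pr}_m\subset\cD^r_m=\cD^{pr}_{m+1}$, and that $(1-\vp)M\subset\cD_m^{pr}$ for $m\gg0$. For $x\in M$ we abbreviate $z_m((1-\vp)x)$ to $z_m(x)$.

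\begin{lemma}\label{lem:z}
For $x\in M$ we have $\vp(z_{m+1}(x))=R_mz_m(x)$. The sequence $z_m(x)$ is bounded for both $v_r$ and $v_{pr}$.
\end{lemma}

\begin{proof}
The maps $\vp\circ z_{m+1}$ and $R_m\circ z_m$ on $\cD_{m+1}^{pr}$ are $j_m$-semilinear. By \eqref{eq:JR} they agree on $(1+\pi)\vp^{m+1}(D^{pr})$, so they are equal. For $m\gg0$ the map $R_m$ preserves $v_r$, and \eqref{eq:val} gives $v_{pr}(z_{m+1}(x))=v_r(z_m(x))\ge v_{pr}(z_m(x))/p$. Boundedness follows.
\end{proof}

\subsection{Passage to the limit}

Fix a non-principal ultrafilter on the set of indices $m$. Divide the ring of bounded sequences in $C$ by the ideal of those tending to $0$ along the ultrafilter. The result is a valued field containing $C$, and we let $\cC$ be its completion.

Let $\sB$ be the completion of $\tB^{pr}$ for $\min(v_r,v_{pr})$, and $\sB'$ that of $\tB^r$ for $v_r$. The inclusion and $\vp$ extend to maps $\sB\to\sB'$, and $\theta_a$ extends to $\sB'$. We have $t\in\sB$ and $\theta_a(t)=0$. If $(g_m)$ is bounded for $v_r$, we write $\ell(g_m)\in\cC$ for the class of the sequence $(\theta_a(g_m))$.

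The formula $\vartheta(x)=\ell(\vp^{-m}x)$ defines a ring homomorphism $\bigcup_s\tA^s\to\cO_\cC$, by \eqref{eq:val}. It extends by $p$-adic continuity to $\tA$, and then to an embedding $\vartheta:\tB\to\cC$. Its image $\cK$ has value group $\ZZ$.

\begin{lemma}\label{lem:disjoint}
We have $\vartheta(L)=L$, and $\cK$ and $C$ are linearly disjoint over $L$.
\end{lemma}

\begin{proof}
Modulo any power of $p$, the orbits of $\vp$ on $W(\overline{\mathbb{F}}_p)$ are finite. So $\vartheta$ maps this ring into itself. It is bijective there because it is so modulo $p$.

A finite-dimensional $L$-subspace of $C$ has an orthogonal basis. Since $C$ and $L$ have the same residue field, the valuations of the members of this basis are distinct modulo $\ZZ$. They are therefore linearly independent over $\cK$.
\end{proof}

The next lemma is the analytic core of the paper. Its second assertion is the one that will let us go beyond the leading term.

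\begin{lemma}\label{lem:key}
Let $g_m\in\sB$ be bounded for $v_r$, with $\vp(g_{m+1})-g_m=O(p^m)$.
\begin{itemize}
\item[(a)] We have $\ell(g_m)=\vartheta(G)$ for some $G\in\tB$. If $g_m\in\tA^{pr}$, then $G$ is the weak limit of $\vp^m(g_m)$.
\item[(b)] If $\ell(g_m)=0$, then $g_m=O(p^m)$.
\end{itemize}
\end{lemma}

\begin{proof}
By density we may assume that $g_m\in\tB^{pr}$. Choose an integer $c\ge0$ with $v_r(g_m)\ge-c$ and $v_r(\vp(g_{m+1})-g_m)\ge m-c$. Then
\[
w_k\big(\vp^{m+1}(g_{m+1})-\vp^m(g_m)\big)\ge p^m(m-c-k)/r,\qquad w_{-c-1}(\vp^m(g_m))\ge p^m/r.
\]
Deleting the terms $p^i[x_i]$ with $i<-c$ from $\vp^m(g_m)$ thus gives a weakly Cauchy sequence in $p^{-c}\tA$. Its limit $G$ satisfies $w_k(\vp^m(g_m)-G)\to\infty$ for every $k$.

We now prove a general estimate. Let $(b_m)$ be a non-decreasing sequence of integers, and let $f_m\in\tB^{pr}$. Suppose that $\epsilon_m=\vp(f_{m+1})-f_m$ satisfies $v_r(\epsilon_m)\ge b_m$, and that $w_k(\vp^m(f_m))\to\infty$ for all $k<\sup b_m$. Put $\alpha_m=v_{pr}(f_m)-b_m$. We claim that
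\begin{equation}\label{eq:claim}
v_r(f_m)\ge b_m+\min(0,\alpha_m/p),\qquad\alpha_{m+1}\ge b_m-b_{m+1}+\min(0,\alpha_m/p).
\end{equation}
For $k<b_m$, write $f_m=\vp^l(f_{m+l})-\sum_{i<l}\vp^i(\epsilon_{m+i})$. Each term of the sum has $w_k\ge p^i(b_m-k)/r\ge(b_m-k)/r$, and $w_k(\vp^l(f_{m+l}))\to\infty$ as $l\to\infty$. So $k+r\,w_k(f_m)\ge b_m$. For $k\ge b_m$ we have
\[
k+r\,w_k(f_m)=\big(1-\tfrac1p\big)k+\tfrac1p\big(k+pr\,w_k(f_m)\big)\ge b_m+\alpha_m/p.
\]
This proves the first inequality. The second follows, since $v_{pr}(f_{m+1})=v_r(f_m+\epsilon_m)$.

Fix an integer $b$, and let $G_b$ be the sum of the terms $p^i[x_i]$ of $G$ with $i<b$. Apply \eqref{eq:claim} with $b_m=b$ and $f_m=g_m-\vp^{-m}(G_b)$. We get $\liminf\alpha_m\ge0$, and then $\liminf v_r(f_m)\ge b$. Hence $\ell(g_m)-\vartheta(G)\in p^b\cO_\cC$. As $b$ is arbitrary, (a) follows.

If $\ell(g_m)=0$, then $G=0$, and \eqref{eq:claim} applies with $b_m=m-c$ and $f_m=g_m$. The second inequality shows that $\alpha_m$ is bounded below, and the first then gives (b).
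\end{proof}

By Lemmas~\ref{lem:z} and~\ref{lem:key}, for $x\in M$ the weak limit $Y(x)=\lim\vp^m(z_m(x))$ exists in $\tA\otimes T$. It is fixed by $G_{F_\infty}$. We put
\[
y(x)=\ell(z_m(x))=\vartheta(Y(x))\in\cK\otimes V.
\]
For an embedding $\tau:E\to C$ over $\Qp$, let $V_\tau=C\otimes_{\tau,E}V$, and let $y_\tau(x)$ be the image of $y(x)$ in $\cC\otimes_CV_\tau$. We make $\cC$ into a $\Lambda^\eta$-algebra through $(\vartheta\otimes\tau)\circ j$, so that $y_\tau$ is $\Lambda^\eta$-linear.

\begin{proposition}\label{prop:iso}
The map $\Lambda^\eta\to\cC$ is injective, and $y_\tau$ induces an isomorphism $\cC\otimes_{\Lambda^\eta}M\cong\cC\otimes_CV_\tau$. It is compatible with morphisms $T\to T'$, provided that $a$ is large enough for both.
\end{proposition}

\begin{proof}
The map $j$ embeds $\Lambda^\eta$ in the field $\bA[1/p]$, whence the injectivity.

Fix a large $m$. The ring $\bA'=\vp^{1-m}(\bA)$ is free over $\bA$ on the elements $j_m(\gamma_1^i)$, $0\le i<p^{m-1}$, and $j_m$ identifies $\bA'/\varpi$ with the fraction field of $\Lambda^\eta/\varpi$. Every element of $(\cD^r_m)^\eta$ is the $\eta$-projection of a sum $\sum_i\gamma_1^i\big((1+\pi)\vp^m(\xi_i)\big)$, and $z_m$ sends it to $\sum_ij_m(\gamma_1^i)J_m\xi_i$. So $z_m:(\cD_m^r)^\eta\to\bA'\otimes_\bA D$ is injective modulo $\varpi$. The kernel of $1-\vp$ on $M/\varpi$ lies in the finite group $(D/\varpi)^{\vp=1}$, and $M/\varpi$ has rank at least $d$ over $\Lambda^\eta/\varpi$. Hence there are $x_1,\dots,x_d\in M$ such that the $z_m(x_i)$ form a basis of $\bA'\otimes_\bA D$, and so of $\tA\otimes T$.

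Modulo $p$, the determinant of the $Y(x_i)$ is that of the $\vp^m(z_m(x_i))$ times the convergent product $\prod_{l\ge m}\vp^l(\det R_l)$, which is a unit. So the $y_\tau(x_i)$ span $\cC\otimes_CV_\tau$. Both spaces in the statement have dimension $d$, and the map is an isomorphism.

Finally let $g:T\to T'$ be a morphism, and mark the objects attached to $T'$ by a prime. The map $g_m=J'_m\,g\,J_m^{-1}$ is $\bA^r$-linear and equals $g+O(p^m)$. We have $z_m'(gx)=g_mz_m(x)$, so $y'(gx)=g\,y(x)$.
\end{proof}

\subsection{Comparison with the Hodge--Tate decomposition}

Put $n=m+a$. The map $\kappa_n=\theta_a\circ j_m$ is the surjection $\Lambda^\eta\to\Zp[\mu_{p^{n-1}}]\otimes\cO$ sending $\gamma_1$ to $\zeta_{p^{n-1}}$. Up to conjugacy, its $\tau$-components are all the characters of conductor $p^n$ extending $\eta$. For $\alpha\in F_n\otimes E$ put
\[
\ev_n(\alpha)=\frac{\sum_\sigma\kappa_n(\sigma)^{-1}\sigma(\alpha)}{\sum_\sigma\kappa_n(\sigma)^{-1}\sigma(\zeta_{p^n})},
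\]
where $\sigma$ runs over $\Gamma/\Gamma_n$. This map kills $F_{n-1}\otimes E$ and sends $\sigma(\zeta_{p^n})$ to $\kappa_n(\sigma)$. So it takes values in $F_{n-1}\otimes E$.

For $x\in M$ and $i\in I$, let $\exp^*_{n,i}(x)\in F_n\otimes E$ be the coefficient of $\fv_i$ in the dual exponential of $x$ over $F_n$. Define
\[
\beta_{n,i}(x)=(-k_i)!\,p^{n(1-k_i)}\ev_n\big(\exp^*_{n,i}(x)\big),\qquad\beta_n=(\beta_{n,i})_{i\in I}.
\]
The map $\beta_n$ is $\kappa_n$-semilinear. The kernel of the dual exponential is $H^1_g$, and $H^1_g=H^1_f$ for twists of large conductor, since their Tate duals have no crystalline periods \cite[\S3]{BK}. So for $n\gg0$ each component of $\beta_n$ is the specialisation map from $M$ to
\[
H^1_{/f}(\Qp,V(\kappa^{-1}))=H^1(\Qp,V(\kappa^{-1}))/H^1_f(\Qp,V(\kappa^{-1}))
\]
for the corresponding character $\kappa$, followed by a linear injection.

\begin{proposition}\label{prop:limit}
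The elements $\beta_{n,i}(x)$ are bounded in $C\otimes E$, uniformly in $n$ and $x\in M$. For fixed $x$, their class in $\cC\otimes E$ is $u_i^*(y(x))$.
\end{proposition}

\begin{proof}
Extend $\exp^*_{n,i}$ and $\beta_{n,i}$ to $D^{p^{-n}}$ by the formula in Theorem~\ref{thm:CC}(c). Since $\iota_n\circ\vp=\iota_{n-1}$, we have $\beta_{n,i}(x)=\beta_{n,i}((1-\vp)x)$ for $n\gg0$. For $\xi\in D^r$ write
\[
\iota_a(\xi)=\sum_i\sum_{l\ge0}c_{i,l}(\xi)\,t^{l+k_i}\fv_i.
\]
The maps $c_{i,l}:D^r\to F_a\otimes E$ are continuous, and $c_{i,0}=u_i^*\circ\theta_a$.

If $m\ge a$, then $\ev_n(\zeta_{p^n}\alpha)=\alpha$ for all $\alpha\in F_a\otimes E$. Indeed $\zeta_{p^n}\zeta_{p^a}^l=\gamma_m^l(\zeta_{p^n})$ and $\kappa_n(\gamma_m^l)=\zeta_{p^a}^l$. As $\iota_n((1+\pi)\vp^m(\xi))=\zeta_{p^n}\exp(t/p^n)\iota_a(\xi)$, we obtain
\[
\beta_{n,i}\big((1+\pi)\vp^m(\xi)\big)=\sum_{l=0}^{-k_i}\frac{(-k_i)!}{(-k_i-l)!}\,p^{nl}c_{i,l}(\xi)\eqqcolon\beta'(\xi).
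\]
By \eqref{eq:Pi} and continuity, $\beta'(F(\Pi_m)\xi)=\theta_a(F)\beta'(\xi)$ for $F\in\bA^r$. Let $u^*_{i,m}$ be the $C\otimes E$-linear form on $C\otimes V$ sending each $\theta_a(e_l)$ to $\beta'(e_l)$. Then $\beta'=u^*_{i,m}\circ\theta_a\circ J_m$, and by equivariance
\[
\beta_{n,i}(x)=u^*_{i,m}\big(\theta_a(z_m(x))\big).
\]
The formula for $\beta'$ shows that $u^*_{i,m}\to u_i^*$. This proves the result for fixed $x$. The bound is uniform because $M$ is finitely generated over $\Lambda$.
\end{proof}

\section{Results on linear independence}\label{S:indep}

\subsection{An asymptotic expansion}

Let $q(X,k)=\sum_{l\ge0}q_l(k)X^l\in\QQ[k]\lb X\rb$ be the series determined by
\[
q(X,0)=1,\qquad q(X,k+1)=(1-kX)\,q(X,k).
\]
Thus $q_0=1$ and $q_1=-k(k-1)/2$. We extend the valuation $v_r$ to $\sB'[1/t]$.

\begin{definition}
A \emph{Frobenius series} is a formal series $\sum_{l\ge0}(f_{l,m})_m\,X^l$ whose coefficients are bounded sequences in $\sB$, such that for every $N\ge0$ the truncation $f_m^{[N]}=\sum_{l\le N}(p^m/t)^lf_{l,m}$ satisfies
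\[
\vp\big(f^{[N]}_{m+1}\big)-f_m^{[N]}=O\big(p^{(N+1)m}\big).
\]
Its \emph{symbol} is $\sum_l\ell(f_{l,m})X^l$. We write $\cR\subset\cC\lb X\rb$ for the set of all symbols.
\end{definition}

Note that $\vp(p^{m+1}/t)=p^m/t$. Hence the Frobenius series form a ring, containing $X$ and the sequences $(\vp^{-m}c)_m$ for $c\in L$. So $\cR$ is an $L[X]$-algebra.

\begin{proposition}\label{prop:leading}
The first non-zero coefficient of a non-zero element of $\cR$ lies in $\cK$.
\end{proposition}

\begin{proof}
Given a Frobenius series, put $g_m^N=(t/p^m)^Nf_m^{[N]}\in\sB$ and $g_m^{-1}=0$. Then
\[
\vp(g_{m+1}^N)-g_m^N=O(p^m),\qquad g_m^N=(t/p^m)\,g_m^{N-1}+f_{N,m}.
\]
Suppose that $g_m^{N-1}=O(p^m)$. Then $g^N_m$ is bounded for $v_r$, and $\ell(g^N_m)=\ell(f_{N,m})$ because $\theta_a(t)=0$. By Lemma~\ref{lem:key} this coefficient lies in $\cK$, and if it is zero then $g_m^N=O(p^m)$. We conclude by induction on $N$.
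\end{proof}

\begin{proposition}\label{prop:expansion}
For every $x\in M$ we have $q(X,\Theta)\,y(x)\in\cR\otimes V$.
\end{proposition}

\begin{proof}
We start with a formal identity. Let $\nabla=t\,d/dt$ act on $\QQ\lb t,\hbar\rb$. Put $c=(e^\hbar-1)/\hbar$, and consider the operators
\[
\mathcal S=\sum_{l\ge0}\hbar^lt^{-l}q_l(\nabla),\qquad\mathcal G=e^{ct}e^{\hbar\nabla}.
\]
We have $\mathcal S(t^k)=t(t-\hbar)\cdots(t-(k-1)\hbar)$. So for an indeterminate $w$,
\[
\mathcal S(e^{wt})=(1+\hbar w)^{t/\hbar},\qquad\mathcal G(e^{wt})=e^{(c+e^\hbar w)t}.
\]
Since $1+\hbar(c+e^\hbar w)=e^\hbar(1+\hbar w)$, it follows that $\mathcal S\mathcal G=e^t\mathcal S$.

Fix $N$. Multiply this identity on the left by $t^N$ and reduce modulo $\hbar^{N+1}$. Its coefficients become identities in the ring of differential operators $\QQ[t,e^t][\nabla]$, which acts faithfully on $\QQ\lb t\rb$. This ring also acts on $\widehat D^r$, with $e^t=1+\pi$. There the series $\mathcal G$ has positive radius of convergence in $\hbar$, and its value at $\hbar=p^m$ is $1+\Pi_m$. Hence the operator $B_m=\sum_{l\le N}p^{lm}t^{N-l}q_l(\nabla)$ satisfies
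\begin{equation}\label{eq:intertwine}
B_m\Pi_m-\pi B_m=O\big(p^{(N+1)m}\big).
\end{equation}

The limit defining $\nabla$ converges for both $v_r$ and $v_{pr}$, so $q_l(\nabla)e_i\in\sB\otimes V$. Let $Q_l$ be the $\sB\otimes E$-linear endomorphism of $\sB\otimes V$ with $Q_le_i=q_l(\nabla)e_i$, and put $Q_{[m]}=\sum_{l\le N}(p^m/t)^lQ_l$. Write $\vp(e_i)=\sum_kF_k(\Pi_m)e_k$, where the $F_k$ are bounded independently of $m$. By \eqref{eq:intertwine} and Lemma~\ref{lem:telescope},
\[
B_m\vp(e_i)=t^NQ_{[m]}J_m\vp(e_i)+O\big(p^{(N+1)m}\big).
\]
As $\nabla$ commutes with $\vp$, the left side equals $t^N\vp(Q_{[m+1]})\vp(e_i)$. Also $J_m\vp(e_i)=R_m^{-1}\vp(e_i)$. Therefore
\[
\vp(Q_{[m+1]})R_m=Q_{[m]}+O\big(p^{(N+1)m}\big).
\]
Together with Lemma~\ref{lem:z}, this says that the coordinates of $\sum_l(Q_lz_m(x))_mX^l$ in a $\Qp$-basis of $V$ are Frobenius series.

It remains to find their symbols. By Theorem~\ref{thm:CC}(c), $\theta_a$ maps $\widehat D^r$ into $\bigoplus(F_a\otimes E)u_i$, on which $\gamma_m$ acts as $\exp(p^m\Theta)$ for $m\ge a$. So $\theta_a\circ\nabla=\Theta\circ\theta_a$, and $\theta_a(Q_l)=q_l(\Theta)$. Hence $\ell(Q_lz_m(x))=q_l(\Theta)y(x)$.
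\end{proof}

\subsection{Linear relations with constant coefficients}

Fix $\tau$, and write $\rho$ for the linear action of $G_{\Qp}$ on $V$. Let $\fg\subset\End_C(V_\tau)$ be the $C$-span of the Lie algebra of $\rho(G_{\Qp})$, and let $\fh=[\fg,\fg]$. Sen's theorem \cite{Sen} gives $\Theta\in\fg$.

Let $\bx$ belong to the $\nu$-th tensor power of $M$ over $\Lambda^\eta$, and let $\VV$ be the $\nu$-th tensor power of $V$ over $E$. By multilinearity we obtain $Y(\bx)\in\tB\otimes\VV$ and $y(\bx)\in\cK\otimes\VV$.

\begin{definition}
Let $\Ann(\bx)$ be the space of $C$-linear forms on $\VV_\tau$ that vanish on $y_\tau(\bx)$. Let $\fs\subset\End_C(V_\tau)$ be the Lie algebra of elements that preserve $\Ann(\bx)$.
\end{definition}

\begin{theorem}\label{thm:relations}
For $A\in\fh$, every coefficient of $q(X,\Theta)^{-1}A\,q(X,\Theta)$ lies in $\fs$.
\end{theorem}

\begin{proof}
Let $U$ be the smallest $L$-subspace of $L\otimes\VV$ with $y(\bx)\in\cK\otimes_LU$. Write $y(\bx)=\sum y_ib_i$ for a basis $(b_i)$ of $U$. The $y_i\in\cK$ are linearly independent over $L$, hence over $C$ by Lemma~\ref{lem:disjoint}. So $\Ann(\bx)$ is the annihilator of the image $U_\tau$ of $U_C=C\otimes_LU$ in $\VV_\tau$.

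Let $H$ be the absolute Galois group of $\Qp^{\mathrm{ab}}$. It fixes $L$ and $Y(\bx)$. So $\rho(H)$ preserves the $L$-subspace attached in the same way to $Y(\bx)$. Applying $\vartheta$, we see that $\rho(H)$ preserves $U$.

Write $\mathbf q$ for $q(X,\Theta)^{\otimes\nu}$. We claim that every $L$-linear form $\lambda_0$ on $L\otimes\VV$ vanishing on $U$ extends to a series $\sum\lambda_lX^l$ of such forms on $L\otimes\VV$ that vanishes on $\mathbf qU$; the $\lambda_l$ with $l>0$ need not vanish on $U$. Suppose that $\lambda=\sum_{l<N}\lambda_lX^l$ vanishes on $\mathbf qU$ modulo $X^N$. For $b\in U$, let $\mu(b)\in C$ be the coefficient of $X^N$ in $\lambda(\mathbf qb)$. Since $\cR$ is an $L[X]$-algebra, Proposition~\ref{prop:expansion} gives $\lambda(\mathbf q\,y(\bx))\in\cR$. By Proposition~\ref{prop:leading} we have $\sum y_i\mu(b_i)\in\cK$. Linear disjointness now forces $\mu(b_i)\in L$ for every $i$. We may thus take for $\lambda_N$ any $L$-linear extension of $-\mu$, and the claim follows.

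Apply the claim to a basis of the annihilator of $U$. The common kernel of the resulting series is a direct summand of $(C\otimes\VV)\lb X\rb$ of rank $\dim U$. It contains the direct summand $\mathbf qU_C\lb X\rb$, so the two are equal. It follows that $\mathbf qU_C\lb X\rb$ is preserved by $g\otimes1$ for $g\in H$. It is also preserved by $g\otimes\rho(g)$, which commutes with $\Theta$ and preserves $U_C$. Hence it is preserved by $\rho(H)$.

So the stabiliser of $\mathbf qU_\tau\lb X\rb$ in $\mathrm{GL}(V_\tau)$ is an algebraic group containing $\rho(H)$. Its Lie algebra contains $\fh$, because $\rho(G_{\Qp})/\rho(H)$ is abelian. Conjugating by $q(X,\Theta)$ gives the result.
\end{proof}

\subsection{Calculations on Lie algebras}\label{ss:lie}

Let $\sE_{ij}\in\End_C(V_\tau)$ be the elementary matrix sending $u_j$ to $u_i$. Write $j\leadsto i$ if $u_i\in V'_\tau$ for every subrepresentation $V'$ with $u_j\in V'_\tau$. Call a set of indices \emph{closed} if it contains $i$ whenever it contains some $j$ with $j\leadsto i$.

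\begin{proposition}\label{prop:lie}
Assume \textup{(H)}.
\begin{itemize}
\item[(a)] The spaces $V'_\tau$, for $V'$ a subrepresentation, are exactly the spans of the $u_i$ with $i$ in a closed set.
\item[(b)] If $j\leadsto i$ and $i\ne j$, then $\sE_{ij}\in\fs$.
\end{itemize}
\end{proposition}

\begin{proof}
Assume first (H2). Part (a) is clear, and we show that $\fs=\End(V_\tau)$. The algebra $\fh$ is semisimple and acts irreducibly, and $\fs$ contains $\fh$ and the scalars. By complete reducibility and Schur's lemma, any endomorphism $B$ with $[B,\fh]\subset\fs$ lies in $\fs$. This applies to $\Theta\in\fg$. It also applies to $\Theta(\Theta-1)$, by the coefficient of $X$ in Theorem~\ref{thm:relations}.

Let $V_k$ be the eigenspaces of $\Theta$. The operators $\operatorname{ad}\Theta$ and $\operatorname{ad}(\Theta^2)$ act on $\Hom(V_k,V_l)$ by $l-k$ and $l^2-k^2$, and these numbers determine $(k,l)$ if $k\neq l$. So $\fs$ is normalised by the projector onto each $V_k$, and therefore contains it. Choose $V_k=Cu$ of dimension one, and let $V^\circ$ be the sum of the other eigenspaces. Then $\fs=\fs_{-}\oplus\fs_0\oplus\fs_{+}$, with $\fs_-\subset\Hom(Cu,V^\circ)$, $\fs_+\subset\Hom(V^\circ,Cu)$ and $\fs_0$ block diagonal. The space $Cu+\fs_-u$ is $\fs$-stable, so $\fs_-=\Hom(Cu,V^\circ)$. Dually $\fs_+=\Hom(V^\circ,Cu)$. These two spaces generate $\mathfrak{sl}(V_\tau)$.

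Now assume (H1), and label the $u_i$ by their weights, so that $\Theta u_i=iu_i$. For $i\ne j$, draw an arrow $j\to i$ if some element of $\fg$ has non-zero $(i,j)$ entry. Since $\Theta\in\fg$, the $\fg$-stable subspaces are the spans of the sets of basis vectors that no arrow leaves. Fix a composition series of $V$. Its graded pieces remain irreducible under $\fg$. So a $\fg$-stable subspace is determined by the set of graded pieces to which it contributes. Both $\rho(G_{\Qp})$ and $\operatorname{Aut}(C/\tau E)$ normalise $\fg$ and preserve the series, so they preserve every $\fg$-stable subspace. Such a subspace is therefore of the form $V'_\tau$. This proves (a), and shows that $j\leadsto i$ if and only if there is a path from $j$ to $i$.

Call a pair $(j,i)$ of distinct weights \emph{good} if $\sE_{ij}\in\fs$. We establish four rules.
\begin{enumerate}
\item If $(j,i)$ and $(i,k)$ are good and $j\ne k$, then $(j,k)$ is good.
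\item An arrow $j\to i$ with $i>j$ is good.
\item Let $(j,i)$ be good. If $i\to k$ and $k\ne j$, then $(j,k)$ is good. If $k\to j$ and $k\ne i$, then $(k,i)$ is good.
\item If $(j,i)$ is good and $i\to j$, then $(i,j)$ is good.
\end{enumerate}
Rule (1) follows by taking a bracket. Any arrow is detected by an eigenvector $A=\sum_lA_l\sE_{l+c,l}\in\fg$ of $\operatorname{ad}\Theta$ with $c\ne0$, and $A=c^{-1}[\Theta,A]$ lies in $\fh$. By Theorem~\ref{thm:relations}, $\fs$ contains the coefficients of
\begin{equation}\label{eq:ratio}
\sum_l\frac{q(X,l)}{q(X,l+c)}\,A_l\,\sE_{l+c,l}.
\end{equation}
For $c>0$ and $w=1/X$, the ratio in \eqref{eq:ratio} is $w^c/\prod_{i=l}^{l+c-1}(w-i)$. These functions are linearly independent as $l$ varies: divide by $w^c$ and consider the smallest pole. This gives (2). For any $c\ne0$, the first two coefficients of \eqref{eq:ratio} show that $A$ and $A'=\sum_ll\,A_l\sE_{l+c,l}$ lie in $\fs$. If $(j,i)$ is good, $\fs$ thus contains
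\begin{align*}
[A,\sE_{ij}]&=A_i\sE_{i+c,j}-A_{j-c}\sE_{i,j-c},\\
[A',\sE_{ij}]&=iA_i\sE_{i+c,j}-(j-c)A_{j-c}\sE_{i,j-c}.
\end{align*}
When $c\ne j-i$ we can separate the two terms, which gives (3). When $c=j-i$ and $A_i\ne0$ we get $\sE_{jj}-\sE_{ii}\in\fs$. The component of $A$ on which this element acts by $2$ is $A_i\sE_{ji}$, which gives (4).

Let $l_0\to l_1\to\dots\to l_s\to l_0$ be a cycle without repetitions. If $(l_0,l_1)$ is good, then so is $(l_0,l_s)$ by (3), and so is the preceding arrow $(l_s,l_0)$ by (4). Some arrow of the cycle is good by (2), so all of them are. By (1), all pairs within a strongly connected component are good.

By (1) again, it remains to find one good pair in $P\times P'$, whenever $P\leadsto P'$ are distinct components with no other component between them. There is an arrow $j\to i$ with $j\in P$ and $i\in P'$. If $P$ or $P'$ has a second element, (3) supplies a good pair. Otherwise, by (a), $V$ has a subquotient which is a non-split de Rham extension of a character of weight $j$ by a character of weight $i$. Since $H^1_g$ vanishes for a character of negative weight \cite[\S3]{BK}, we have $i>j$, and (2) applies.
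\end{proof}

Let $\cA$ be the associative algebra spanned by the $\sE_{ij}$ with $j\leadsto i$.

\begin{corollary}\label{cor:orbit}
Assume \textup{(H)}. If $\omega\in\Ann(\bx)$ is an eigenvector for the diagonal matrices, then $\omega\circ g^{\otimes\nu}\in\Ann(\bx)$ for all $g\in\cA$.
\end{corollary}

\begin{proof}
Consider the smallest subspace containing $\omega$ and stable under the off-diagonal $\sE_{ij}\in\cA$. It lies in $\Ann(\bx)$, and it is spanned by eigenvectors for the diagonal matrices. So it is stable under the Lie algebra $\cA$, hence under the connected group $\cA^\times$, which is Zariski dense in $\cA$.
\end{proof}

\subsection{The position of the Bloch--Kato subspaces}\label{ss:position}

For a $\Lambda$-submodule $Z\subset M$, let $\rank(Z;V/V')$ be the rank of its image in $H^1_{\Iw}(\Qp,V/V')$.

\begin{theorem}\label{thm:local}
Assume \textup{(H)}. Let $Z\subset M$ be a $\Lambda$-submodule, and put
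\[
\nu=\min_{V'}\big\{\rank(Z;V/V')+h(V')\big\},
\]
where $V'$ runs over the subrepresentations of $V$.
\begin{itemize}
\item[(a)] For all but finitely many $\kappa$ of finite order extending $\eta$, the image of $Z$ spans a subspace of dimension $\nu$ in $H^1_{/f}(\Qp,V(\kappa^{-1}))$.
\item[(b)] There is an integer $c$ with the following property. If $n\gg0$, $x\in M$ and $\beta_n(x)\in\beta_n(Z)[1/p]$, then $p^c\beta_n(x)\in\beta_n(Z)$.
\end{itemize}
\end{theorem}

\begin{proof}
The dual exponential is functorial and $\Fil^0\DdR$ is exact. So for almost all $\kappa$ the dimension in (a) is at most $\nu$.

Choose generators $x_l$ of $Z$, finite in number. We claim that, for every $\tau$, the largest absolute value of a $\nu\times\nu$ minor of the matrix $(\beta_{n,i}(x_l)_\tau)_{i,l}$ is bounded away from $0$ for $n\gg0$. This implies (a). It also implies (b). Indeed, apply Cramer's rule in each field factor of $F_{n-1}\otimes E$. By Proposition~\ref{prop:limit} we get $\beta_n(x)=\sum c_l\beta_n(x_l)$, with $c_l\in F_{n-1}\otimes E$ bounded independently of $n$ and $x$. A fixed power of $p$ takes the $c_l$ into $\Zp[\mu_{p^{n-1}}]\otimes\cO=\kappa_n(\Lambda^\eta)$.

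Suppose that the claim fails for some $\tau$. There are finitely many $V'$, and we take $a$ large enough for all the quotients $V/V'$. Choose the ultrafilter so that all the minors tend to $0$ along it. Let $\mathcal Z\subset\cC\otimes_CV_\tau$ be the span of $y_\tau(Z)$. By Proposition~\ref{prop:limit}, the forms $u_i^*|_{\mathcal Z}$ with $i\in I$ span a space of dimension less than $\nu$.

For $J\subset I$, let $N(J)$ be the set of $j$ with $j\leadsto i$ for some $i\in J$. Its complement is closed, so it corresponds to a subrepresentation $V'$, and $h(V')\le\#(I\setminus J)$. By Proposition~\ref{prop:iso}, the forms $u_j^*|_{\mathcal Z}$ with $j\in N(J)$ span a space of dimension
\[
\rank(Z;V/V')\ge\nu-\#(I\setminus J).
\]
Rado's theorem on independent transversals \cite[\S11.2]{Ox} says that these inequalities, for all $J$, imply the existence of a subset $I'\subset I$ of size $\nu$ and of indices $j(i)\leadsto i$, for $i\in I'$, such that the $u_{j(i)}^*|_{\mathcal Z}$ are linearly independent. So there is a pure tensor $\bx$ of $\nu$ elements of $Z$ for which $\bigwedge_{i\in I'}u^*_{j(i)}$ does not belong to $\Ann(\bx)$.

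On the other hand, $\omega=\bigwedge_{i\in I'}u_i^*$ does belong to $\Ann(\bx)$. The matrix $g=\sum_{i\in I'}\sE_{i,j(i)}$ lies in $\cA$, and $\omega\circ g^{\otimes\nu}=\bigwedge_{i\in I'}u^*_{j(i)}$. This contradicts Corollary~\ref{cor:orbit}.
\end{proof}

Put $h=h(V)$. An element of $\Sym^b\bigwedge^hM$ is a form of degree $b$ on the Grassmannian of $h$-dimensional quotients of $M\otimes_{\Lambda^\eta}\operatorname{Frac}\Lambda^\eta$.

\begin{theorem}\label{thm:dense}
Assume \textup{(H2)}. If such a form is not identically zero on the Grassmannian, then it vanishes at the quotient $H^1_{/f}(\Qp,V(\kappa^{-1}))$ for only finitely many $\kappa$ of finite order extending $\eta$.
\end{theorem}

\begin{proof}
Lift the form to a tensor $\bx$ of degree $hb$. If it vanishes at infinitely many $\kappa$, then $(\bigwedge_{i\in I}u_i^*)^{\otimes b}\in\Ann(\bx)$ for a suitable $\tau$ and ultrafilter, by Proposition~\ref{prop:limit}. Here $\cA=\End(V_\tau)$. By Corollary~\ref{cor:orbit}, the form defined by $y_\tau(\bx)$ vanishes at all $C$-points of the Grassmannian of $V_\tau$, and hence identically. This contradicts Proposition~\ref{prop:iso}.
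\end{proof}

\section{Selmer groups and Shafarevich--Tate groups}

We return to the global setting. For each $\eta$, let $Z\subset M$ be the image of $\HH^1(T)^\eta$.

\subsection{Selmer ranks}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Let $W=V(\kappa^{-1})$. By \S\ref{ss:iw}, after discarding finitely many $\kappa$ we may assume the following. The local cohomology of $W$ at the primes of $S$ vanishes, apart from $H^1(\Qp,W)$, which has dimension $d$. The space $H^1(G_{\QQ,S},W)$ is spanned by the image of $\HH^1(T)^\eta$ and has dimension $r^\eta(V)$. The kernel of its localisation at $p$ has dimension $r^\eta(0)$. In particular
\[
H^1_f(\QQ,W)=\ker\big(H^1(G_{\QQ,S},W)\to H^1_{/f}(\Qp,W)\big).
\]
We have $\rank(Z;V/V')=r^\eta(V)-r^\eta(V')$. So Theorem~\ref{thm:local}(a) gives the formula for almost all $\kappa$ of finite order. Twisting by a power of $\chi$ preserves (H) and permutes the ranks $r^\eta$ in the obvious way. We may therefore apply this to each of the finitely many Tate twists of $V$ with $0<h<d$.

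For the remaining $\kappa$, recall that $H^1_f(\Qp,W)$ has dimension $d-h(W)$. If $h(W)=0$, both sides of the formula equal $r^\eta(V)$. If $h(W)=d$, both equal $r^\eta(0)$, since $r^\eta(V')\le r^\eta(0)+\dim V'$.
\end{proof}

\begin{corollary}\label{cor:ranks}
Assume \textup{(H)}, and write $W=V(\kappa^{-1})$.
\begin{itemize}
\item[(a)] There are integers $c_1,c_0$ with $\dim H^1_f(K_n,V)=c_1p^{n-1}+c_0$ for $n\gg0$.
\item[(b)] If $r^\eta(V')=\max\{0,\,d^-(V(\eta^{-1}))-\dim V/V'\}$ for all $V'$, then \eqref{eq:expected} holds for almost all algebraic $\kappa$ extending $\eta$.
\item[(c)] Under \textup{(H2)}, for almost all algebraic $\kappa$ extending $\eta$,
\[
\dim H^1_f(\QQ,W)=\max\big\{\delta^{\eta^{-1}}(V^*(1)),\ \delta^\eta(V)+d^-(W)-h(W)\big\}.
\]
\item[(d)] If \textup{(H2)} holds and $V\cong V^*(1)$, then for almost all $\kappa$ of $p$-power order every class in $H^1_f(\QQ,W)$ is trivial at $p$.
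\end{itemize}
\end{corollary}

\begin{proof}
For (a), sum over the characters of $\Gamma/\Gamma_n$. For (b), note that $\dim V/V'+h(V'(\kappa^{-1}))\ge h(W)$, with equality for $V'=V$. In (c) only $V'=0$ and $V'=V$ occur, and $r^\eta(V)$ is given by \eqref{eq:euler}. For almost all $\kappa$, Poitou--Tate duality identifies the kernel of localisation at $p$ with the dual of $H^2(G_{\QQ,S},W^*(1))$. So $r^\eta(0)=\delta^{\eta^{-1}}(V^*(1))$. In (d) we have $\eta=1$ and $d^-(W)=h(W)=d/2$, so the Selmer group has dimension $r^\eta(0)$.
\end{proof}

\subsection{Bloch--Kato--Shafarevich--Tate groups}

As in \cite{Kob} and \cite{LLZ}, we compare consecutive layers by means of the Poitou--Tate sequence.

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Condition (H) is stable under duality, so it suffices to bound $\sha_n=\sha(K_n,T^*(1))$. Let $\X_n$ be the Pontryagin dual of $H^1_f(K_n,V^*(1)/T^*(1))$. Its $\cO$-torsion is dual to $\sha_n$, and there is an exact sequence
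\begin{equation}\label{eq:PT}
H^1(G_{K_n,S},T)\to\bigoplus_{v\mid S}H^1_{/f}(K_{n,v},T)\to\X_n\to H^2(G_{K_n,S},T).
\end{equation}
The groups $H^1_{/f}(K_{n,v},T)$ are torsion-free. By \eqref{eq:descent} and \eqref{eq:PT}, the $\cO$-module $\X_n$ is generated by $O(p^n)$ elements, and hence so is $\sha_n$.

Take $\eta$-components. There is a non-zero $P\in\Lambda^\eta$ which, for all $n$, kills
\begin{enumerate}
\item the cokernels of $\HH^1(T)^\eta\to H^1(G_{K_n,S},T)^\eta$ and $M\to H^1(F_n,T)^\eta$;
\item the terms of the direct sum in \eqref{eq:PT} with $v\nmid p$;
\item the $\cO$-torsion of $H^2(G_{K_n,S},T)^\eta=\HH^2(T)^\eta_{\Gamma_n}$.
\end{enumerate}
For (1) and (2) this follows from \S\ref{ss:iw}. For (3), choose $P$ so that multiplication by $P$ on $\HH^2(T)^\eta$ factors through a free $\Lambda^\eta$-module.

Let $s\in\X_n^\eta$ be torsion, with $n\gg0$. By (3), (2) and (1), $P^3s$ is the image of some $x\in M$. A non-zero integer multiple of $x$ maps to $0$ in $\X_n$, so $\beta_n(Px)\in\beta_n(Z)[1/p]$ by \eqref{eq:PT} and (1). Theorem~\ref{thm:local}(b) gives $z\in Z$ with $\beta_n(p^cPx-z)=0$. The element $\gamma_{n-1}-1$ vanishes at the characters of conductor less than $p^n$. So $(\gamma_{n-1}-1)(p^cPx-z)$ maps to $0$ in $H^1_{/f}(F_n,T)$. By (2), $Pz$ maps to $0$ in $\X_n$. Hence
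\[
p^cP^5(\gamma_{n-1}-1)s=0.
\]
The element $(\gamma_{n-1}-1)s$ is also killed by $\Phi_n=(\gamma_n-1)/(\gamma_{n-1}-1)$, which generates the kernel of $\kappa_n$. By Weierstrass preparation, $\kappa_n(P)$ divides a fixed power of $p$ in $\kappa_n(\Lambda^\eta)$ for $n\gg0$. Letting $\eta$ vary, we find $c'$ such that $p^{c'}(\gamma_{n-1}-1)$ kills $\sha_n$ for all large $n$.

Now $p-\Phi_n$ is divisible by $\gamma_{n-1}-1$, and $\Phi_n$ acts on $\sha_n$ as corestriction to $K_{n-1}$ followed by restriction. So $p^{c'+1}$ kills the cokernel of $\sha_{n-1}\to\sha_n$. Therefore $\len\sha_n\le\len\sha_{n-1}+O(p^n)$, and we conclude by summing over $n$.
\end{proof}

\subsection{Symmetric powers}

The following argument is well known; compare \cite[\S3]{CS}.

\begin{lemma}\label{lem:WL}
Let $K$ be the field cut out by $\mu_p$ and the semisimplification of $T/\varpi$. If the cyclotomic $\mu$-invariant of $K$ is zero, then $\delta^\eta(V)=\delta^\eta(V^*(1))=0$ for all $\eta$.
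\end{lemma}

\begin{proof}
The groups $H^2(G_{K(\mu_{p^n}),S},\mu_p)$ have bounded order, because the $p$-ranks of the class groups and the numbers of primes above $S$ are bounded. The Galois groups involved have $p$-cohomological dimension at most $2$. So corestriction is surjective on $H^2$, and $\HH^2$ is right exact. Thus $\HH^2$ is finite on each constituent of $T/\varpi$, and $\HH^2(T)/\varpi$ is finite. Hence $\HH^2(T)$ is torsion. The same applies to $T^*(1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The algebra $\fg$ attached to $V_f$ contains $\mathfrak{sl}_2$, so $\Sym^bV_f$ satisfies (H2). The field $K$ of Lemma~\ref{lem:WL} is abelian over $\QQ$, and its $\mu$-invariant is zero by \cite{FW}. Corollary~\ref{cor:ranks}(c) now gives \eqref{eq:expected}. If $W$ has weight $-1$, then $b$ is odd and $d^-(W)=h(W)=(b+1)/2$, so the Selmer group vanishes.

Suppose that the weight is not $-1$. Then $s=0$ lies at distance at least $\frac12$ from the centre of the functional equation of $L(W^*(1),s)$. The form $f$ does not have CM, so its symmetric powers are cuspidal automorphic \cite{NT21}. The completed $L$-function is therefore entire, and it is non-zero at $s=0$ by \cite{JS} and the functional equation. So $\ord_{s=0}L(W^*(1),s)$ is the order of the pole of the archimedean factor. By the usual recipe for this factor, that order is $d^-(W)-h(W)\ge0$ if $W$ has weight $\le-2$. It is $0$ if $W$ has weight $\ge0$, and in that case $d^-(W)\le h(W)$.
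\end{proof}

\appendix
\section{Strong irreducibility at $p$}

We justify the examples in the introduction. Representations are taken over $\overline{\QQ}_p$.

\begin{lemma}\label{lem:induced}
Let $W$ be an irreducible de Rham representation of $G_{\Qp}$ with distinct Hodge--Tate weights. If $W$ is not strongly irreducible, it is induced from a finite extension $F\ne\Qp$. If $W$ is also crystalline, its multiset of Frobenius eigenvalues is stable under multiplication by some root of unity $\zeta\ne1$.
\end{lemma}

\begin{proof}
On a small open normal subgroup, $W$ is a direct sum of at least two irreducible representations. They have disjoint weights, so they are pairwise non-isomorphic. By Clifford theory $W$ is induced from the stabiliser $G_F$ of one of them. The projectors onto the summands span a copy of $\operatorname{Ind}_F^{\Qp}1$ in $\End W$. If $W$ is crystalline, this forces $F$ to be unramified. Then $W$ is isomorphic to its twist by any character of $\Gal(F/\Qp)$.
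\end{proof}

Let $f$ have weight $\ge2$ and level prime to $p$. If $f$ is ordinary, the local constituents of its symmetric powers are characters. If it is not, $V_f$ is irreducible at $p$, and by Lemma~\ref{lem:induced} it is strongly irreducible unless $a_p=0$. So all the symmetric powers satisfy (H1) when $a_p\ne0$.

Ramanujan's form has $a_3=252$, $a_5=4830$ and $a_7=-16744$, each non-zero and divisible by the corresponding prime. The classical congruences $a_n\equiv n\sigma_1(n)\pmod{15}$ and $a_n\equiv n\sigma_3(n)\pmod 7$ give residual reducibility. So Theorem~\ref{thm:C} applies for $p=3,5,7$.

\begin{proposition}
Let $\mathcal E/\QQ$ be an elliptic curve with $j$-invariant $(x^2+10x+5)^3/x$, where $x\in\QQ$ and $\ord_5(x)=1$. Then Theorem~\ref{thm:C} applies to $\mathcal E$ with $p=5$.
\end{proposition}

\begin{proof}
The formula parametrises $X_0(5)$, so $\mathcal E[5]$ is reducible. The $j$-invariant has valuation $2$ at $5$. After a quadratic twist, which affects neither hypothesis, the minimal discriminant has valuation $4$. Inertia then acts on the Weil--Deligne representation through the two tame characters of order $3$. Frobenius interchanges them, so $V_5\mathcal E$ is irreducible at $5$.

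Suppose that it is induced from a character $\phi$ of a quadratic extension $F/\QQ_5$. Its inertial type is unchanged on twisting by the character of $F/\QQ_5$, so $F$ is unramified. On inertia, $\phi$ is a Lubin--Tate character times a character of order $3$. Its reduction is thus an odd power of a fundamental character of order $24$, and differs from its own fifth power. Then $\mathcal E[5]$ is irreducible at $5$, a contradiction. By Lemma~\ref{lem:induced}, $V_5\mathcal E$ is strongly irreducible at $5$.
\end{proof}

\end{document}
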